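\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title[Uniformization for regular foliations]{Simultaneous uniformization for regular foliations on surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\F{\mathcal F}
\def\O{\mathcal O}
\def\tX{\widetilde X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tang}{Tang}

\begin{document}

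\begin{abstract}
A surface of general type with a regular holomorphic foliation is shown to be a quotient of a bounded domain in $\C^2$. It follows that such a surface has at most two regular foliations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Bers' simultaneous uniformization theorem \cite{Ber} is one of the few general sources of compact quotients of bounded domains.
It implies that a smooth family of curves of genus at least two, over a compact curve of genus at least two, is covered by a bounded domain in $\C^2$ (see \cite{Gri}).
Such a family is a special case of a regular foliation, that is, a holomorphic foliation without singular points.
Regular foliations on compact complex surfaces which are not of general type were classified by Brunella \cite{Bru}.
On surfaces of general type, there are also examples with dense leaves: irreducible quotients of the bidisc, and their coverings branched along curves transverse to the foliation.
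Brunella proved that in the general type case the universal covering is always fibered by discs over the disc, and Buonerba and Bogomolov \cite[Section~4]{BuBo} studied the resulting monodromy.
These works leave open whether the universal covering is a bounded domain, and how many regular foliations one surface can carry.
We settle both problems:

\begin{thm}[Theorems~\ref{unifsurf}, \ref{two} and \ref{three}] \label{main}
Let $X$ be a smooth projective complex surface of general type with a regular foliation $\F$. Then the following hold:

\smallskip

\noindent
(i) The universal covering $\tX$ is biholomorphic to a bounded pseudoconvex domain in $\C^2$, in such a way that the lifted leaves are the fibers of the first projection.

\smallskip

\noindent
(ii) If $\F'$ is another regular foliation on $X$, then the locus where $\F$ and $\F'$ are tangent is a disjoint union of smooth curves transverse to both. On $\tX$, the two foliations are the pullbacks of the coordinate foliations by an equivariant map to the bidisc, which is a local isomorphism off these curves and sends each lifted curve onto the graph of an automorphism of the disc.

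\smallskip

\noindent
(iii) $X$ carries at most two regular foliations.
\end{thm}

The bound in (iii) is attained by quotients of the bidisc by lattices preserving the factors, whereas a complex torus has infinitely many regular foliations.
By (iii), every compact complex surface with three or more regular foliations is covered by the classification in \cite{Bru}.

The counting problem has been considered before when all leaves are compact.
Catanese \cite{Cat} asked whether a surface can have three Kodaira fibrations.
Surfaces with two were studied by Catanese and Rollenske \cite{CaRo}.
Salter \cite{Sal} constructed smooth $4$-manifolds with arbitrarily many surface bundle structures, Chen \cite{Che} showed that the Atiyah--Kodaira manifold has exactly two, and Llosa Isenrich and Py \cite{LlPy} found restrictions on the fundamental group of a surface with several Kodaira fibrations.
Theorem~\ref{main} includes this case (Corollary~\ref{kodaira}).

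The difficulty in (i) is that the leaves need not be compact.
There is then no map to a finite dimensional Teichm\"uller space, and the theorem of Bers does not apply.
Nor is it enough to know that $\tX$ is a family of discs, since Glutsyuk \cite{Glu} found Stein families of discs which admit no simultaneous uniformization.
We construct the second coordinate directly.
By the compactness of $X$, parallel transport between the lifted leaves is quasiconformal.
Solving the Beltrami equation gives a function $W$ on $\tX$ which is univalent on each leaf.
We then show that on each leaf, the transverse $\bar\partial$-derivative of $W$ extends to an entire function vanishing at infinity, so that $W$ is holomorphic.
This is an adaptation of the method of Bers, and it is close to the study of families of open Riemann surfaces by Earle and Fowler \cite{EaFo}.

For (ii), we apply S\l odkowski's extension theorem \cite{Slo}, whose use in Teichm\"uller theory goes back to \cite{EKK}.
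It provides a holomorphic section through every point of $\tX$, and the Schwarz lemma shows that at a point of tangency this section must follow the tangency curve.
For (iii), we show that a third foliation would make the conormal bundles of two of the foliations isomorphic near such a curve.
This is ruled out by a ramified version of Keel's computation \cite{Kee} on the infinitesimal neighbourhood of the diagonal in the square of a curve.

Theorem~\ref{main} does not give a list of all regularly foliated surfaces of general type.
In particular, we do not know the answer to the following:

\begin{ques}
In Theorem~\ref{main}~(ii), is the image of $\pi_1(X)$ in the automorphism group of the bidisc always discrete?
\end{ques}

Section~\ref{sec2} collects the facts we need on foliations, quasiconformal maps and holomorphic motions.
Section~\ref{sec3} contains the uniformization theorem, which we prove over bases of any dimension.
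The proof of Theorem~\ref{main} is given in Section~\ref{sec4}.

\section{Preliminaries} \label{sec2}

All manifolds are connected, and $\D\subseteq\C$ is the open unit disc.
For a compact complex manifold $X$, we write $\tX$ for its universal covering and $\Gamma$ for the group of covering transformations.

\subsection{Regular foliations}

\begin{defn}[Regular foliation and tangency divisor]
A {\em regular foliation} $\F$ on a smooth surface $X$ is given by a line subbundle $N_{\F}^{*}\subseteq\Omega^1_X$, called its {\em conormal bundle}.
For distinct regular foliations $\F_1$ and $\F_2$, the {\em tangency divisor} $\Tang(\F_1,\F_2)$ is the zero divisor of the wedge product $N^{*}_{\F_1}\otimes N^{*}_{\F_2}\to K_X$.
Thus
\begin{equation} \label{tang}
K_X\cong N^{*}_{\F_1}\otimes N^{*}_{\F_2}\otimes \O_X(\Tang(\F_1,\F_2)).
\end{equation}
\end{defn}

\begin{thm}[\cite{Bru}, see also {\cite[Section~4]{BuBo}}] \label{brunella}
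Let $\F$ be a regular foliation on a smooth projective surface $X$ of general type.
Then there is a surjective holomorphic submersion $p\colon\tX\to\D$ whose fibers are biholomorphic to $\D$ and are the leaves of the lifted foliation.
\end{thm}

\begin{rem}[Developing map] \label{develop}
We call $p$ a {\em developing map} of $\F$.
Its composition with an automorphism of $\D$ is again a developing map.
Since $\Gamma$ permutes the leaves, there is a homomorphism $\rho\colon\Gamma\to\Aut(\D)$ with $p\circ\gamma=\rho(\gamma)\circ p$.
The Poincar\'e metric induces a metric on $N_{\F}^{*}$ whose curvature is pulled back from $\D$.
Hence $c_1(N^{*}_{\F})^2=0$.
\end{rem}

\subsection{Quasiconformal maps}

We extend functions in $L^\infty(\D)$ by zero to $\C$.
Let $C_0(\C)$ be the Banach space of continuous functions on $\C$ which tend to zero at infinity.

\begin{thm}[Ahlfors--Bers \cite{AhBe}, see also {\cite[Chapter~5]{AIM}}] \label{AB}
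For $\mu\in L^\infty(\D)$ with $\|\mu\|_\infty<1$, there is a unique quasiconformal homeomorphism $f=f^{\mu}$ of $\C$ such that $f_{\bar z}=\mu f_z$ and $f(z)=z+O(1/z)$ at infinity.
The map $\mu\mapsto f^\mu-\mathrm{id}$ from the open unit ball of $L^\infty(\D)$ to $C_0(\C)$ is holomorphic.
If $\dot f$ is its derivative at $\mu$ in a direction $\dot\mu$, then $V:=\dot f\circ f^{-1}$ satisfies
$$
\frac{\partial V}{\partial\bar w}=\left(\frac{\dot\mu}{1-|\mu|^2}\cdot\frac{f_z}{\overline{f_z}}\right)\circ f^{-1}
$$
as a distribution on $\C$.
\end{thm}

The right hand side is bounded and vanishes almost everywhere outside $f(\D)$.
Moreover,
\begin{equation} \label{bounded}
f^\mu(\D)\subseteq\{|w|\le 2\},
\end{equation}
by the classical bound for the values omitted by a univalent function $z+O(1/z)$ on $\{|z|>1\}$.

\begin{lem}[Extension by zero] \label{zero}
Let $D\subseteq\C$ be a bounded open set and put $\delta(w):=\dist(w,\C\setminus D)$.
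Let $V\in C_0(\C)$, and assume that $\nu:=\partial V/\partial\bar w$ is a bounded function which vanishes almost everywhere outside $D$.
Let $v$ be a continuous function on $D$ such that $V-v$ is holomorphic on $D$ and $v/\delta$ is bounded.
Then $V=v$ on $D$ and $V=0$ on $\C\setminus D$.
\end{lem}

\begin{proof}
Extend $v$ by zero to a continuous function on $\C$.
Take a smooth function $\chi\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.
Then $\chi_\varepsilon:=\chi(\delta/\varepsilon)$ is Lipschitz with compact support in $D$.
Since $\partial v/\partial \bar w=\nu$ on $D$, any test function $\psi$ on $\C$ satisfies
$$
-\int\chi_\varepsilon v\,\frac{\partial\psi}{\partial\bar w}=\int\chi_\varepsilon\nu\psi+\int v\psi\,\frac{\partial\chi_\varepsilon}{\partial\bar w}.
$$
The last integrand is supported in $\{0<\delta\le2\varepsilon\}$, where $v=O(\varepsilon)$ and $\partial\chi_\varepsilon/\partial\bar w=O(1/\varepsilon)$.
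The area of this set tends to zero with $\varepsilon$.
In the limit, we obtain $\partial v/\partial\bar w=\nu$ on all of $\C$.
By Weyl's lemma, $V-v$ is entire.
It vanishes at infinity, and so it is zero.
\end{proof}

\subsection{Holomorphic motions}

A {\em holomorphic motion} of a set $E\subseteq\C$ is a family of injective maps $h_t\colon E\to\C$, $t\in\D$, such that $h_0$ is the inclusion and $t\mapsto h_t(z)$ is holomorphic for every $z\in E$.

\begin{thm}[S\l odkowski \cite{Slo}, see also {\cite[Chapter~12]{AIM}}] \label{slod}
Every holomorphic motion of a subset of $\C$ extends to a holomorphic motion of $\C$ consisting of homeomorphisms of $\C$.
\end{thm}

\begin{defn}[Bers domain]
Let $T\subseteq\C^k$ be a domain containing $0$.
A {\em Bers domain over $T$} is an open set
$$
\mathcal B=\{(t,w)\in T\times\C\ |\ w\in f_t(\D)\},
$$
where the $f_t$ are quasiconformal homeomorphisms of $\C$ such that $f_0=\mathrm{id}$, the map $(t,z)\mapsto f_t(z)$ is continuous, and $t\mapsto f_t(z)$ is holomorphic whenever $|z|\ge1$.
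\end{defn}

\begin{defn}[Section and rigid section]
Let $\mathcal B$ be a Bers domain over $\D$.
By a {\em section}, we mean a holomorphic section of $\mathcal B\to\D$ defined on the whole disc, or its image.
The image is a closed irreducible curve in $\mathcal B$.
A section $C$ is {\em rigid} if, for every $x\in C$ outside a discrete subset, $C$ is the only section through $x$.
\end{defn}

\begin{lem} \label{sections}
Let $\mathcal B$ be a Bers domain over $\D$. Then the following hold:

\smallskip

\noindent
(1) Every point of $\mathcal B$ lies on a section.

\smallskip

\noindent
(2) If $C$ is a section and $x\notin C$, then some section through $x$ is disjoint from $C$.

\smallskip

\noindent
(3) A rigid section is disjoint from every other section.
\end{lem}

\begin{proof}
The maps $f_t$ restrict to a holomorphic motion of $E:=\{|z|\ge1\}$.
Extend it to a motion $h_t$ of $\C$ by Theorem~\ref{slod}.
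A given point of $\mathcal B$ can be written as $(t_0,h_{t_0}(z))$ with $z\notin E$.
By injectivity, $h_t(z)\notin f_t(E)$ for all $t$.
Hence $t\mapsto(t,h_t(z))$ is a section, which proves (1).

For (2), write $C$ as the graph of a function $c$.
Moving $c(0)$ to $c(t)$ gives a holomorphic motion of $E\cup\{c(0)\}$, and we apply the same argument to this motion.

For (3), let $C'$ be rigid and let $C\ne C'$ be a section.
Since $C\cap C'$ is discrete, there is a point $x\in C'\setminus C$ through which $C'$ is the only section.
The section given by (2) is then $C'$.
\end{proof}

\section{Uniformization for families of discs} \label{sec3}

The aim of this section is the following theorem.
No discreteness is assumed for the image of $\rho$.

\begin{thm}[Simultaneous uniformization] \label{unif}
Let $X$ be a compact complex manifold and $T\subseteq\C^k$ a bounded domain which is star-shaped with respect to $0$.
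Let $p\colon\tX\to T$ be a surjective holomorphic submersion whose fibers are biholomorphic to $\D$.
Assume that $p$ is equivariant with respect to a homomorphism $\rho\colon\Gamma\to\Aut(T)$.
Then there is a holomorphic function $W$ on $\tX$ with $|W|\le2$ such that $(p,W)$ is a biholomorphic map onto a Bers domain over $T$.
\end{thm}

Put $F_t:=p^{-1}(t)$ and identify $F_0$ with $\D$.
We give $\tX$ the lift of a Hermitian metric on $X$, and $T$ its Bergman metric.
The orthogonal complement of $\ker dp$ is a $\Gamma$-invariant connection for $p$.
Both metrics are $\Gamma$-invariant and $X$ is compact, so the horizontal lift of tangent vectors has bounded norm.
As $\tX$ is complete, parallel transport is defined along every smooth path in $T$.
Let
$$
\Psi_t\colon \D=F_0\longrightarrow F_t
$$
be the parallel transport along the segment from $0$ to $t$.
Then $(t,z)\mapsto\Psi_t(z)$ is a diffeomorphism $T\times\D\to\tX$, each $\Psi_t$ preserves the orientation, and $\Psi_0=\mathrm{id}$.
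Let $\mu_t$ be the Beltrami coefficient of $\Psi_t$.

\begin{lem}[Uniform estimates] \label{estimates}
The following hold:

\smallskip

\noindent
(1) We have $\|\mu_t\|_\infty<1$ for every $t$, and the map $t\mapsto\mu_t$ from $T$ to $L^\infty(\D)$ is of class $C^1$.

\smallskip

\noindent
(2) For every $t$, the first derivatives of $\Psi_t(z)$ with respect to $t$ have length bounded independently of $z\in\D$.
\end{lem}

\begin{proof}
By H.~Cartan's theorem, $\Aut(T)$ is a Lie group acting properly on $T$.
Consider the smooth manifold
$$
P:=\{(\varphi,x)\in\Aut(T)\times\tX\ |\ \varphi(0)=p(x)\},
$$
which we allow to be disconnected.
The group $\Gamma$ acts on $P$ by $\gamma(\varphi,x)=(\rho(\gamma)\varphi,\gamma x)$.
The projection $P\to\tX$ is proper, and hence $P/\Gamma$ is compact.

For $\varphi\in\Aut(T)$, let $\Psi^\varphi_t\colon F_{\varphi(0)}\to F_{\varphi(t)}$ be the parallel transport along the path $s\mapsto\varphi(st)$, $0\le s\le1$.
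The map
$$
P\times T\to\tX;\quad ((\varphi,x),t)\mapsto\Psi^\varphi_t(x)
$$
is smooth and $\Gamma$-equivariant, where $\Gamma$ acts trivially on the factor $T$.
Let $\mu_t^\varphi(x)$ be the Beltrami differential of $\Psi_t^\varphi$ at $x$.
It is an antilinear endomorphism of the line $\ker dp_x$, and this line does not depend on $t$.

The norm of $\mu^\varphi_t(x)$, the norms of its first and second derivatives in $t$, and the lengths of the first derivatives of $\Psi_t^\varphi(x)$ in $t$ are continuous $\Gamma$-invariant functions on $P\times T$.
Each of them therefore attains a maximum on $P\times K$ for every compact set $K\subseteq T$.
The maximum of the first one is less than $1$, because $\Psi_t^\varphi$ is an orientation preserving diffeomorphism.
Taking $\varphi=\mathrm{id}$, we get (2) and the inequality in (1).
The bound on the second derivatives and Taylor's formula give the $C^1$ property.
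\end{proof}

Using Theorem~\ref{AB}, put $f_t:=f^{\mu_t}$ and $D_t:=f_t(\D)$.
We define a continuous function $W$ on $\tX$ by
$$
W(\Psi_t(z)):=f_t(z).
$$
The maps $\Psi_t$ and $f_t|_{\D}$ have the same Beltrami coefficient.
Hence $W$ restricts to a biholomorphic map $F_t\to D_t$.

\begin{lem} \label{koebe}
There is a constant $M$ such that
$$
|d(W|_{F_t})(\xi)|\le M\,|\xi|\,\dist(W(x),\C\setminus D_t)
$$
for all $t\in T$, $x\in F_t$ and $\xi\in T^{1,0}_xF_t$.
\end{lem}

\begin{proof}
By the compactness of $X$, there is $c>0$ with the following property: for each $x\in\tX$, there is an injective holomorphic map $\iota\colon\D\to F_{p(x)}$ with $\iota(0)=x$ and $|\iota'(0)|\ge c$.
Koebe's one-quarter theorem gives $|(W\circ\iota)'(0)|\le4\dist(W(x),\C\setminus D_t)$.
So we can take $M=4/c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unif}]
Fix $j\in\{1,\ldots,k\}$ and write $\bar\partial_j:=\partial/\partial\bar t_j$.
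Take local holomorphic coordinates $(t,y)$ on $\tX$ in which $p(t,y)=t$, and write $\Psi_t(z)=(t,Y(t,z))$.
For $y=Y(t,z)$ and small $h\in\C^k$, we have
\begin{align*}
W(t+h,y)-W(t,y)={}&\bigl(f_{t+h}(z)-f_t(z)\bigr)\\
&-\bigl(W(t+h,Y(t+h,z))-W(t+h,Y(t,z))\bigr).
\end{align*}
The map $t\mapsto f_t-\mathrm{id}\in C_0(\C)$ is of class $C^1$ by Theorem~\ref{AB} and Lemma~\ref{estimates}~(1), and $\partial W/\partial y$ is continuous by Cauchy's formula.
Thus $W(\cdot,y)$ is real differentiable, its difference quotients are locally bounded in $(t,y)$, and
\begin{equation} \label{dbar}
\bar\partial_jW(t,y)=\bar\partial_jf_t(z)-\frac{\partial W}{\partial y}(t,y)\,\bar\partial_jY(t,z).
\end{equation}
By Vitali's theorem, the left hand side is holomorphic in $y$.

We now fix $t$ and regard the terms of \eqref{dbar} as functions of $w=f_t(z)$.
The first term on the right is the restriction to $D_t$ of
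$$
V:=(\bar\partial_jf_t)\circ f_t^{-1}\in C_0(\C).
$$
By Theorem~\ref{AB} with $\dot\mu=\bar\partial_j\mu_t$, the distribution $\partial V/\partial\bar w$ is a bounded function which vanishes almost everywhere outside $D_t$.

For the second term, consider the vector field $\xi:=(\bar\partial_jY)\,\partial/\partial y$ on $F_t$.
Since $\bar\partial_jt=0$, it is the $(1,0)$-part of $\bar\partial_j\Psi_t$.
So it does not depend on the coordinate $y$, and it is bounded by Lemma~\ref{estimates}~(2).
Define a continuous function $v$ on $D_t$ by
$$
v(W(x)):=d(W|_{F_t})(\xi_x).
$$
By Lemma~\ref{koebe}, the quotient $v/\dist(\cdot,\C\setminus D_t)$ is bounded.
By \eqref{dbar}, the function $V-v$ on $D_t$ corresponds to $\bar\partial_jW$, and so it is holomorphic.

Lemma~\ref{zero} now gives $V=v$ on $D_t$ and $V=0$ outside $D_t$.
In other words,
$$
\bar\partial_jW=0\ \text{ on }\tX,\qquad \bar\partial_jf_t(z)=0\ \text{ for }|z|\ge1,
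$$
for every $j$.
Hence $W$ is holomorphic, and the maps $f_t$ define a Bers domain $\mathcal B$ over $T$.
The holomorphic map $(p,W)\colon\tX\to\mathcal B$ is bijective, and therefore biholomorphic.
Finally, $|W|\le2$ by \eqref{bounded}.
\end{proof}

\section{Proof of main theorem} \label{sec4}

Throughout this section, $X$ is a smooth projective surface of general type.

\subsection{One foliation}

\begin{thm}[Uniformization of foliated surfaces] \label{unifsurf}
Let $\F$ be a regular foliation on $X$ with developing map $p$.
Then $p\colon\tX\to\D$ is isomorphic over $\D$ to a Bers domain which is bounded and pseudoconvex in $\C^2$.
\end{thm}

\begin{proof}
By Theorem~\ref{brunella}, Remark~\ref{develop} and Theorem~\ref{unif}, we can identify $\tX$ with a bounded Bers domain $\mathcal B$.
Let $(t_0,w_0)$ be a boundary point of $\mathcal B$.
If $|t_0|=1$, the function $1/(t-t_0)$ is holomorphic on $\mathcal B$ and tends to infinity at this point.
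Otherwise $w_0=f_{t_0}(z)$ for some $z$ with $|z|\ge 1$, and the function $1/(w-f_t(z))$ has the same properties.
Thus $\mathcal B$ is holomorphically convex, and hence pseudoconvex.
\end{proof}

In particular, Lemma~\ref{sections} applies to the sections of any developing map.

\subsection{Two foliations}

In this subsection, $\F_1$ and $\F_2$ are distinct regular foliations on $X$, with developing maps $p_1,p_2$ and monodromies $\rho_1,\rho_2$.
The pullback of $\Tang(\F_1,\F_2)$ to $\tX$ is the zero divisor of $dp_1\wedge dp_2$.

\begin{prop}[Rigidity of tangency curves] \label{rigid}
Let $C$ be an irreducible component of $\{dp_1\wedge dp_2=0\}\subseteq\tX$.
Then $C$ is a rigid section of $p_1$ and of $p_2$, and there is $g\in\Aut(\D)$ such that $p_2=g\circ p_1$ on $C$.
\end{prop}

\begin{proof}
At the points of $C$, we have $dp_2=\lambda\,dp_1$ as covectors on $\tX$, where $\lambda$ is a nowhere vanishing holomorphic function on $C$.
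Let $x\in C$, and let $s$ be any section of $p_1$ through $x$.
At least one exists by Lemma~\ref{sections}~(1).
The map $p_2\circ s\colon\D\to\D$ has derivative $\lambda(x)$ at $p_1(x)$.
By the Schwarz--Pick lemma,
\begin{equation} \label{pick}
|\lambda(x)|\,\frac{1-|p_1(x)|^2}{1-|p_2(x)|^2}\le1.
\end{equation}
A section of $p_2$ through $x$ gives the opposite inequality, so equality holds in \eqref{pick}.
Therefore $p_2\circ s$ is an automorphism of $\D$.
It is the unique automorphism $g_x$ with
$$
g_x(p_1(x))=p_2(x),\qquad g_x'(p_1(x))=\lambda(x).
$$
In particular, it does not depend on $s$.

We claim that $g_x$ does not depend on $x\in C$ either.
If $p_1$ is constant on $C$, then so is $p_2$, and the equality in \eqref{pick} shows that $|\lambda|$, and hence $\lambda$, is constant.
If $p_1$ is not constant on $C$, it is a coordinate on some non-empty open subset of $C$.
There we can write $p_2=\beta\circ p_1$ with $\beta$ holomorphic and $\beta'\circ p_1=\lambda$.
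By the equality in \eqref{pick}, $\beta$ is a local isometry of the Poincar\'e metric.
So it is the restriction of some $g\in\Aut(\D)$.
The identities $p_2=g\circ p_1$ and $\lambda=g'\circ p_1$ then hold on all of $C$ by analytic continuation.
This proves the claim.

Write $g$ for the common value of the $g_x$, and put $Z:=\{p_2=g\circ p_1\}\subseteq\tX$.
Since $\F_1\ne\F_2$, the set $Z$ is an analytic curve, and $C$ is one of its irreducible components.
We have shown that every section of $p_1$ which meets $C$ is contained in $Z$.
If $x\in C$ lies on no other component of $Z$, it follows that every section through $x$ is equal to $C$.
This condition excludes only a discrete subset of $C$.
Hence $C$ is a rigid section of $p_1$, and by symmetry also of $p_2$.
\end{proof}

\begin{thm}[Structure of a pair] \label{two}
Let $\Tang(\F_1,\F_2)=\sum_km_kR_k$ be the irreducible decomposition. Then the following hold:

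\smallskip

\noindent
(i) The curves $R_k$ are smooth, pairwise disjoint, transverse to both foliations and of genus $g_k\ge2$.

\smallskip

\noindent
(ii) The map $(p_1,p_2)\colon\tX\to\D\times\D$ is a local isomorphism outside the inverse image of $\bigcup_kR_k$.
Let $C$ be a component of the inverse image of $R_k$, and let $g$ be as in Proposition~\ref{rigid}.
Then near every point of $C$, there are coordinates $(t,u)$ such that
$$
C=\{u=0\},\qquad p_1=t,\qquad p_2=g(t+u^{m_k+1}).
$$

\smallskip

\noindent
(iii) We have
$$
c_1(X)^2-2c_2(X)=\sum_k\frac{m_k(m_k+2)}{m_k+1}(2g_k-2).
$$
\end{thm}

\begin{proof}
By Proposition~\ref{rigid} and Lemma~\ref{sections}~(3), the inverse image of $\bigcup_kR_k$ is a disjoint union of curves, each of which is a section of both $p_1$ and $p_2$.
In particular, each $R_k$ is smooth and has $\D$ as its universal covering.
This gives (i).

The first assertion of (ii) is the definition of the tangency divisor.
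For the second, take coordinates $(t,u)$ with $t=p_1$ and $C=\{u=0\}$, and put $y:=g^{-1}\circ p_2-p_1$.
No other component of the tangency locus meets $C$, so $\partial y/\partial u$ is $u^{m_k}$ times a unit.
Since $y$ vanishes on $C$, it is $u^{m_k+1}$ times a unit.
We absorb a root of this unit into $u$.

For (iii), let $\gamma\in\Gamma$ preserve $C$ and put $\varphi:=\rho_1(\gamma)$.
Restricting to $C$, we see that $g^{-1}\rho_2(\gamma)g=\varphi$.
Hence $y\circ\gamma=\varphi'(p_1)\,y+O(y^2)$.
The leading term of $y$ therefore identifies the $(m_k+1)$-st power of the normal bundle of $R_k$ with its tangent bundle, and so
$$
(m_k+1)R_k^2=-(2g_k-2).
$$
Put $n_i:=c_1(N^{*}_{\F_i})$ and $R:=\sum_km_kR_k$.
We have $n_i^2=0$ by Remark~\ref{develop}, $n_i\cdot R_k=2g_k-2$ by transversality, and $K_X=n_1+n_2+R$ by \eqref{tang}.
Since $N^{*}_{\F_1}$ is a subbundle of $\Omega_X^1$, we also have $c_2(X)=n_1\cdot(K_X-n_1)$.
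Thus $c_1(X)^2-2c_2(X)=2n_2\cdot R+R^2$, which is the stated sum.
\end{proof}

Let $C$ be as in Theorem~\ref{two}~(ii), and let $\Gamma_C\subseteq\Gamma$ be its stabilizer.
Then $C/\Gamma_C=R_k$ is compact.
After replacing $p_2$ by $g^{-1}\circ p_2$, we have $p_1=p_2$ on $C$, and so $\rho_1=\rho_2$ on $\Gamma_C$.
The next lemma says that the two conormal bundles, although isomorphic on $R_k$, are not isomorphic on any neighbourhood of it.
For the diagonal in the square of a curve, this goes back to \cite{Kee}.

\begin{lem}[Conormal bundles near a tangency curve] \label{nounit}
With this normalization, there is no nowhere vanishing holomorphic function $U$ on a neighbourhood of $C$ such that, for every $\gamma\in\Gamma_C$,
\begin{equation} \label{cocycle}
U\circ\gamma=U\cdot\frac{\varphi'(p_2)}{\varphi'(p_1)}\quad\text{near $C$, where }\varphi=\rho_1(\gamma)=\rho_2(\gamma).
\end{equation}
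\end{lem}

\begin{proof}
Suppose that $U$ exists, and put $m:=m_k$.
The restriction $U|_C$ is $\Gamma_C$-invariant, hence constant, and we may assume that it is $1$.
Let $L$ be the branch of $\log U$ near $C$ which vanishes on $C$.
For $t\in\D$, put
$$
A(t):=\Res\frac{L\,dp_2}{(p_2-t)^2},
$$
where the residue is taken on the leaf $p_1^{-1}(t)$ at its intersection with $C$.
In the coordinates of Theorem~\ref{two}~(ii), $A(t)$ is $m+1$ times the coefficient of $u^{m+1}$ in $L(t,u)$.
So $A$ is holomorphic on $\D$.

Let $\gamma\in\Gamma_C$ and $\varphi=\rho_1(\gamma)$.
As $\varphi$ is a M\"obius transformation, we have
$$
\frac{\varphi'(q)\varphi'(t)}{(\varphi(q)-\varphi(t))^2}=\frac1{(q-t)^2}.
$$
We pull back the residue defining $A(\varphi(t))$ by $\gamma$ and use \eqref{cocycle}.
Since $p_2$ has local degree $m+1$ on the leaf, this gives
\begin{align*}
A(\varphi(t))\,\varphi'(t)&=\Res\left(L+\log\frac{\varphi'(p_2)}{\varphi'(t)}\right)\frac{dp_2}{(p_2-t)^2}\\
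&=A(t)+(m+1)\frac{\varphi''(t)}{\varphi'(t)}.
\end{align*}
On the other hand, put $B(t):=\bar t/(1-|t|^2)$.
Differentiating the logarithm of the identity $1-|\varphi(t)|^2=|\varphi'(t)|(1-|t|^2)$, we get
$$
B(\varphi(t))\,\varphi'(t)=B(t)-\frac12\cdot\frac{\varphi''(t)}{\varphi'(t)}.
$$
Hence the smooth $1$-form $\theta:=(A+2(m+1)B)\,dt$ is invariant under $\rho_1(\Gamma_C)$, and it descends to the compact curve $R_k$.
But
$$
d\theta=2(m+1)\frac{d\bar t\wedge dt}{(1-|t|^2)^2}
$$
is a non-zero constant multiple of the hyperbolic area form.
This contradicts Stokes' theorem.
\end{proof}

\subsection{Three foliations}

\begin{thm}[Number of regular foliations] \label{three}
A smooth projective surface $X$ of general type carries at most two regular foliations.
\end{thm}

\begin{proof}
Suppose that $\F_1,\F_2,\F_3$ are distinct regular foliations with developing maps $p_1,p_2,p_3$.
By Theorem~\ref{unifsurf}, $\tX$ is a bounded domain in $\C^2$.
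Let $\omega$ be a nowhere vanishing holomorphic $2$-form on it, and define non-zero holomorphic functions $a_i$ by
$$
dp_2\wedge dp_3=a_1\omega,\qquad dp_3\wedge dp_1=a_2\omega,\qquad dp_1\wedge dp_2=a_3\omega.
$$
They satisfy
\begin{equation} \label{relation}
a_1\,dp_1+a_2\,dp_2+a_3\,dp_3=0.
\end{equation}

Assume first that none of the $a_i$ has a zero.
By \eqref{tang}, the three conormal bundles are isomorphic, and their common square is $K_X$.
So $K_X^2=0$ by Remark~\ref{develop}.
However, $X$ contains no rational curve because $\tX$ is bounded.
Thus $X$ is a minimal surface of general type and $K_X^2>0$, a contradiction.

We can therefore choose an irreducible component $C$ of $\{a_1a_2a_3=0\}$.
The forms $dp_i$ vanish nowhere, so \eqref{relation} shows that the minimum of the three orders $\ord_Ca_i$ is attained at least twice.
After renumbering, we have
$$
\ord_Ca_1=\ord_Ca_2\le\ord_Ca_3,\qquad\ord_Ca_3\ge1.
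$$
By Proposition~\ref{rigid} for the pair $(\F_1,\F_2)$, the curve $C$ is a rigid section of $p_1$ and of $p_2$.
We normalize $p_2$ so that $p_1=p_2$ on $C$.
This changes the $a_i$ only by units.

By Proposition~\ref{rigid} for the pair $(\F_1,\F_3)$, every component of $\{a_2=0\}$ is a section of $p_1$.
By Lemma~\ref{sections}~(3), it is either equal to $C$ or disjoint from $C$.
In the same way, every component of $\{a_1=0\}$ is a section of $p_2$, and it is either equal to $C$ or disjoint from $C$.
Since $\ord_Ca_1=\ord_Ca_2$, the meromorphic function
$$
U:=\frac{dp_2\wedge dp_3}{dp_1\wedge dp_3}=-\frac{a_1}{a_2}
$$
is holomorphic and nowhere vanishing on a neighbourhood of $C$.
From $\gamma^{*}dp_i=\rho_i(\gamma)'(p_i)\,dp_i$, we see that $U$ satisfies \eqref{cocycle}.
This contradicts Lemma~\ref{nounit}.
\end{proof}

Theorems~\ref{unifsurf}, \ref{two} and \ref{three} together prove Theorem~\ref{main}.

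\subsection{The case of compact leaves}

A {\em Kodaira fibration} is a non-isotrivial holomorphic submersion with connected fibers from a compact complex surface onto a curve.
We identify two of them if they have the same fibers.

\begin{cor} \label{kodaira}
A compact complex surface has at most two Kodaira fibrations.
If it has two, then it has no other regular foliation, and the reduced ramification locus of the induced map to the product of the two bases is a smooth curve which is \'etale over both bases.
\end{cor}

\begin{proof}
The base and the fibers of a Kodaira fibration have genus at least two, and the total space is projective of general type (see \cite{Cat}).
Distinct Kodaira fibrations define distinct regular foliations.
So Theorems~\ref{two} and \ref{three} apply.
\end{proof}

\end{document}
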